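\documentclass[a4paper,10pt,reqno]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\spn}{span}

\title{\textbf{The Levine--Weinberger inequality for the first Dirichlet eigenvalue of arbitrary domains}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We show that every bounded open set in $\R^d$, $d\geq3$, has at least $d+1$ Neumann eigenvalues strictly below its first Dirichlet eigenvalue. Neither convexity nor any regularity of the boundary is required. Together with the known planar result, this settles the first case of the Levine--Weinberger conjecture in every dimension. In dimension three the count is optimal.
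\end{abstract}

\section{Introduction}

The subject of this article is the relative position of the Neumann and Dirichlet eigenvalues
\begin{equation*}
0=\mu_1(\Omega)\leq\mu_2(\Omega)\leq\dots
\qquad\text{and}\qquad
0<\lambda_1(\Omega)\leq\lambda_2(\Omega)\leq\dots
\end{equation*}
of the Laplacian in a non-empty bounded open set $\Omega\subset\R^d$. We define them by
\begin{equation}\label{eq:minmax}
\mu_k(\Omega):=\inf_{\substack{W\subset H^1(\Omega)\\ \dim W=k}}\ \max_{u\in W\setminus\{0\}}
\frac{\int_\Omega|\nabla u|^2}{\int_\Omega u^2},
\end{equation}
and by the same formula with $H^1_0(\Omega)$ for $\lambda_k(\Omega)$. The numbers~\eqref{eq:minmax} are the usual eigenvalues, repeated according to multiplicity, whenever the Neumann spectrum is discrete (for instance, if $\Omega$ is Lipschitz). We do not assume this.

\medskip
The inequality $\mu_k\leq\lambda_k$ is immediate, and one asks by how much the Neumann index can be raised. P\'olya~\cite{Polya} proved that $\mu_2<\lambda_1$, and Payne~\cite{Payne} that $\mu_{k+2}<\lambda_k$ for smooth convex planar domains. In 1986 Levine and Weinberger~\cite{LW} established
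\begin{equation}\label{eq:LW}
\mu_{k+d}(\Omega)\leq\lambda_k(\Omega),\qquad k\geq1,
\end{equation}
for convex domains in any dimension. Their proof uses derivatives of Dirichlet eigenfunctions as trial functions and depends on the sign of the curvatures of $\partial\Omega$. It is conjectured that~\eqref{eq:LW} holds without convexity (see~\cite{BLP} and~\cite[Conj.~3.2.42]{LMP}). For general domains, Friedlander~\cite{Friedlander} and Filonov~\cite{Filonov04} proved that $\mu_{k+1}<\lambda_k$ if $d\geq2$. Rohleder~\cite{Rohleder25,Rohleder26} proved~\eqref{eq:LW} for simply connected planar Lipschitz domains.

\medskip
The case $k=1$ concerns the number of Neumann eigenvalues below the first Dirichlet one, a quantity studied in~\cite{CMS}. It has seen rapid progress this year. Tang and Zhang~\cite{TZ} obtained $\mu_3<\lambda_1$ for all bounded planar Lipschitz domains. Filonov~\cite{Filonov26a} showed that the number in question is at least a constant times $(e/2)^d$, which gives the case $k=1$ in sufficiently large dimensions. In~\cite{Filonov26b} he also proved $\mu_3<\lambda_1$ for every $d\geq3$. The latter is, to our knowledge, the best published estimate for general domains in $\R^3$, and it falls one eigenvalue short of the conjecture.

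\subsection{The main results}

Our purpose is to close the case $k=1$ in all the remaining dimensions.

\begin{theorem}[Levine--Weinberger inequality for the first eigenvalue]\label{thm:main}
Let $d\geq3$ and let $\Omega\subset\R^d$ be any non-empty bounded open set. Then $\mu_{d+1}(\Omega)<\lambda_1(\Omega)$. More precisely,
\begin{equation*}
\mu_{d+1}(\Omega)\leq0.996\,\lambda_1(\Omega).
\end{equation*}
\end{theorem}

\begin{remark}
For $d=3$ the index is optimal. The unit ball has $\lambda_1=\pi^2$ and $\mu_5\approx(3.342)^2>\pi^2$. Thus the least possible number of Neumann eigenvalues below $\lambda_1$ in $\R^3$ is exactly four. No optimality is claimed for the constant $0.996$.
\end{remark}

\begin{remark}
Let $\Omega$ be a Lipschitz domain. If a Neumann eigenfunction with eigenvalue $\mu$ has a nodal domain $D$ compactly contained in $\Omega$, then $\mu=\lambda_1(D)\geq\lambda_1(\Omega)$. By Theorem~\ref{thm:main}, this never happens for the eigenvalues $\mu_2,\dots,\mu_{d+1}$.
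\end{remark}

We obtain Theorem~\ref{thm:main} by combining two estimates of a different nature. To state them, let $\lambda_*(\Omega)$ and $\mu_*(\Omega)$ be the values of $\lambda_1$ and $\mu_2$ for a ball of volume $|\Omega|$. Let $j_1<j_2<\dots$ be the positive zeros of the Bessel function $J_{d/2-1}$, so that the unit ball $B_1$ has $\lambda_1(B_1)=j_1^2$. The first estimate involves the volume only.

\begin{theorem}[Upper bound in terms of the volume]\label{thm:volume}
Let $d\geq2$ and let $\Omega\subset\R^d$ be a non-empty bounded open set. For every integer $m\geq0$,
\begin{equation}\label{eq:volume}
\mu_{m+2}(\Omega)\leq2^{2m/d}\,\mu_*(\Omega).
\end{equation}
\end{theorem}

The case $m=0$ is the Szeg\H{o}--Weinberger inequality~\cite{Szego,Weinberger}, and the case $m=1$ is the theorem of Bucur and Henrot~\cite{BH}. We shall use $m=d-1$.

In view of the Faber--Krahn inequality $\lambda_*\leq\lambda_1$, any bound $\mu_{d+1}\leq\beta\lambda_*$ implies $\mu_{d+1}\leq\beta\lambda_1$. The second estimate shows that this step can be improved by a definite factor.

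\begin{theorem}[Gain over the Faber--Krahn inequality]\label{thm:gain}
Let $d\geq2$. Suppose that $\alpha\in(0,1)$, $\beta>0$, $\gamma>0$ and $\Lambda\in(1,j_2^2/j_1^2)$ satisfy
\begin{equation}\label{eq:cond1}
\alpha\gamma\leq\beta\,(1-\alpha^d)
\end{equation}
and
\begin{equation}\label{eq:cond2}
(\Lambda-1)\left[\frac{j_1^2}{2d\gamma}
+\frac{j_2^2}{j_2^2-\Lambda j_1^2}\left(\frac{j_1^4}{2d^2(d+2)}-1\right)\right]\leq1.
\end{equation}
Then every non-empty bounded open set $\Omega\subset\R^d$ with $\mu_{d+1}(\Omega)\leq\beta\lambda_*(\Omega)$ satisfies
\begin{equation*}
\mu_{d+1}(\Omega)\leq\frac{\beta}{\alpha\Lambda}\,\lambda_1(\Omega).
\end{equation*}
\end{theorem}

\begin{remark}
Such a gain is needed in dimensions three and four. Theorem~\ref{thm:volume} gives only $\beta\approx1.11$ for $d=3$ and $\beta\approx1.02$ for $d=4$. Even P\'olya's conjectured bound for Neumann eigenvalues would give only $\beta\approx1.23$ and $\beta\approx1.09$, respectively.
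\end{remark}

\subsection{The main ideas}

Passing from a Neumann to a Dirichlet eigenvalue through the volume is the route taken in~\cite{Polya,Filonov26a,Filonov26b}. It requires a good bound for $\mu_{d+1}$, and hence trial functions orthogonal to many eigenfunctions.

Weinberger~\cite{Weinberger} made his $d$ trial functions orthogonal to the constants by choosing their centre. Orthogonality to one more function can be achieved by folding the domain along a suitable hyperplane, at the price of covering space twice. This device goes back to Nadirashvili~\cite{Nadirashvili} and was developed in~\cite{GNP,Petrides,BH,FL}. To prove Theorem~\ref{thm:volume} we fold $m$ times in succession, which leads to $dm$ equations in $dm$ unknowns. We arrange the folds into a closed manifold, on which the equations become a section of a vector bundle. That bundle has an explicit section with a single, non-degenerate zero, so the equations are solvable.

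The idea behind Theorem~\ref{thm:gain} is that $\mu_{d+1}$ can be large only if $\Omega$ is thin in some direction. Testing with the corresponding coordinate function shows that the Dirichlet ground state then spends much of its energy on the derivative in that direction. Such an anisotropic function is far from optimal in the Faber--Krahn inequality. We exploit this by stretching $\Omega$ before symmetrising it. Linear changes of variables are also at the heart of the affine spectral inequalities of~\cite{HJM}. The argument ends with a non-local eigenvalue problem in the ball, of the type studied in~\cite{BFNT}.

\subsection{More on high dimensions}

From dimension five on, Theorem~\ref{thm:volume} is sufficient by itself, and it also yields the second case of the conjecture.

\begin{theorem}[The first two eigenvalues: high dimensions]\label{thm:high}
Let $d\geq5$ and let $\Omega\subset\R^d$ be a non-empty bounded open set. Then
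\begin{equation*}
\mu_{k+d}(\Omega)\leq0.995\,\lambda_k(\Omega),\qquad k=1,2.
\end{equation*}
\end{theorem}

We do not prove~\eqref{eq:LW} for all $k$. Each fold doubles the volume needed, so the method is limited to low indices.

\subsection{Organisation of the paper}

Section~\ref{sec:folds} contains the construction of the iterated folds and the topological lemma. Theorems~\ref{thm:volume} and~\ref{thm:high} are proved in Section~\ref{sec:high}. In Section~\ref{sec:low} we prove Theorem~\ref{thm:gain} and use it to complete the proof of Theorem~\ref{thm:main}. All functions are real-valued.

\section{Folding maps}\label{sec:folds}

Throughout this section $d\geq2$ and $m\geq1$. We write
\[
\R^{d+m}=\R^d\oplus\spn(e_1,\dots,e_m),
\]
where $e_1,\dots,e_m$ are orthonormal and orthogonal to $\R^d$.

Put $E_0:=\R^d$. For $i=1,\dots,m$ in turn, choose a line $\ell_i$ through the origin of the $(d+1)$-dimensional space $E_{i-1}\oplus\R e_i$, and let $E_i$ be the orthogonal complement of $\ell_i$ in that space. By induction, $\dim E_i=d$ and we have the orthogonal decomposition
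\begin{equation}\label{eq:decomp}
\R^d\oplus\spn(e_1,\dots,e_i)=E_i\oplus\ell_1\oplus\dots\oplus\ell_i .
\end{equation}

Let $\M$ be the set of all the possible choices $\xi=(\ell_1,\dots,\ell_m)$. It is a tower of $m$ bundles with fibre $\R\mathrm{P}^d$, hence a compact smooth manifold without boundary, of dimension $dm$. The spaces $E(\xi):=E_m$ form a smooth vector bundle $E$ of rank $d$ over $\M$.

We first associate an $m$-fold folding with each point of $\M$. Here $\overline{B}_L$ is the closed ball of radius $L$ about the origin of $\R^d$.

\begin{lemma}\label{lem:fold}
For every $L>0$ there is a continuous map $\M\times\overline{B}_L\ni(\xi,x)\mapsto G_\xi(x)\in\R^{d+m}$ with the following properties.
\begin{itemize}
\item[\textup{(i)}] $G_\xi(x)\in E(\xi)$ and $|G_\xi(x)|\leq|x|$.
\item[\textup{(ii)}] $G_\xi$ is $1$-Lipschitz, and $\overline{B}_L$ is the union of at most $2^m$ closed convex sets, on each of which $G_\xi$ coincides with an affine isometry of $\R^d$ onto $E(\xi)$.
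\end{itemize}
\end{lemma}

\begin{proof}
We define a map $F_i$ from the ball $\{x\in E_{i-1}:|x|\leq L\}$ into $E_i$. The line $\ell_i$ is spanned by
\[
\cos\theta\,e_i+\sin\theta\,n
\]
for some $\theta\in[0,\pi/2]$ and some unit vector $n\in E_{i-1}$. Write $x=x'+tn$ with $x'\perp n$, put $\tau:=L\cos\theta$, and set
\begin{equation}\label{eq:fold}
F_i(x):=x'+\big(\tau-|t-\tau|\big)\big(\cos\theta\,n-\sin\theta\,e_i\big).
\end{equation}
The vector $\cos\theta\,n-\sin\theta\,e_i$ has unit length and is orthogonal to $x'$ and to $\ell_i$. Also $x'\perp\ell_i$. Hence $F_i(x)\in E_i$.

The pair $(\theta,n)$ is determined by $\ell_i$, with two exceptions.
\begin{itemize}
\item If $\theta=0$, then $n$ is arbitrary. In this case $\tau=L\geq t$, so $F_i(x)=x$ whatever $n$ is.
\item If $\theta=\pi/2$, then $n$ is determined up to its sign. In this case $F_i(x)=x'+|t|e_i$, which does not depend on that sign.
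\end{itemize}
Thus $F_i$ depends only on $E_{i-1}$ and $\ell_i$. Formula~\eqref{eq:fold} is continuous in $(E_{i-1},\theta,n,x)$, and these parameters range over a compact set. It follows that $F_i(x)$ is jointly continuous in $(E_{i-1},\ell_i,x)$.

Since $\tau\geq0$, we have $\big|\tau-|t-\tau|\big|\leq|t|$, and so $|F_i(x)|\leq|x|$. The map $F_i$ is $1$-Lipschitz. On each of the half-spaces $\{t\leq\tau\}$ and $\{t\geq\tau\}$ it coincides with an affine isometry of $E_{i-1}$ onto $E_i$. Therefore $G_\xi:=F_m\circ\dots\circ F_1$ has all the required properties.
\end{proof}

The next lemma will produce the orthogonality conditions.

\begin{lemma}\label{lem:zero}
Any $m$ continuous sections $s_1,\dots,s_m$ of $E$ have a common zero in $\M$.
\end{lemma}

\begin{proof}
The rank of the bundle $E^{\oplus m}$ equals the dimension of the closed manifold $\M$. Consequently, all the smooth sections of $E^{\oplus m}$ that are transversal to the zero section have the same number of zeros modulo~$2$. Indeed, any two sections are homotopic, and the mod~$2$ intersection number is a homotopy invariant (see~\cite[Ch.~2, \S4]{GP}). A continuous section without zeros can be approximated by a smooth one without zeros. It is therefore enough to exhibit a transversal section with exactly one zero.

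Let $\pi_i$ denote the orthogonal projection of $\R^{d+m}$ onto $E_i$, and consider the smooth section
\[
S(\xi):=(\pi_me_1,\dots,\pi_me_m).
\]
It vanishes if and only if $E_m=\R^d$. By~\eqref{eq:decomp}, all the lines $\ell_i$ then lie in $\spn(e_1,\dots,e_m)$, and hence $\ell_i\subset\spn(e_1,\dots,e_i)$. As the lines are mutually orthogonal, induction gives $\ell_i=\R e_i$ for all $i$. So the only zero of $S$ is $\xi_0:=(\R e_1,\dots,\R e_m)$.

At $\xi_0$ all the spaces $E_i$ equal $\R^d$. Near $\xi_0$ each $\pi_{i-1}$ thus maps $\R^d$ isomorphically onto $E_{i-1}$, and the recursion
\[
\ell_i=\R\,(e_i+\pi_{i-1}a_i),\qquad a=(a_1,\dots,a_m)\in(\R^d)^m,
\]
defines local coordinates $a$ on $\M$, centred at $\xi_0$. Since $\ell_i\perp E_m$, we get
\[
\pi_me_i=-\pi_m\pi_{i-1}a_i=-a_i+O(|a|^2).
\]
Hence $S$ is transversal to the zero section at $\xi_0$.
\end{proof}

Now let $\Omega\subset\overline{B}_L$ be a non-empty open set. By Lemma~\ref{lem:fold}(ii), the image under $G_\xi$ of the Lebesgue measure on $\Omega$ has a density $\varrho_\xi$ on $E(\xi)$, and
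\begin{equation}\label{eq:density}
0\leq\varrho_\xi\leq2^m,\qquad\int_{E(\xi)}\varrho_\xi=|\Omega|.
\end{equation}
We need to centre this measure continuously in $\xi$. The following lemma is a version of Weinberger's centre of mass; see~\cite{Laugesen} for the approach by minimisation.

\begin{lemma}\label{lem:centre}
Let $g\colon[0,\infty)\to\R$ be continuous, bounded and non-decreasing, with $g(0)=0$ and $g(r)>0$ for $r>0$. Put $\Phi(y):=g(|y|)\,y/|y|$ and $\Phi(0):=0$. For every $\xi\in\M$ there is a unique point $c(\xi)\in E(\xi)$ such that
\begin{equation}\label{eq:centre}
\int_\Omega\Phi\big(G_\xi(x)-c(\xi)\big)\,dx=0,
\end{equation}
and $c$ is continuous on $\M$.
\end{lemma}

\begin{proof}
Let $\Gamma(r):=\int_0^rg$. The function $c\mapsto\int_\Omega\Gamma(|G_\xi(x)-c|)\,dx$ is of class $C^1$ on $E(\xi)$ and tends to infinity with $|c|$. Any of its minimisers solves~\eqref{eq:centre}.

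If $y,z\neq0$ make an angle $\vartheta$, then
\[
\big(\Phi(y)-\Phi(z)\big)\cdot(y-z)
=\big(g(|y|)-g(|z|)\big)\big(|y|-|z|\big)+\big(g(|y|)|z|+g(|z|)|y|\big)(1-\cos\vartheta).
\]
This is positive whenever $y$ and $z$ are linearly independent. Suppose that $c\neq c'$ both solve~\eqref{eq:centre}, and take $y=G_\xi(x)-c$ and $z=G_\xi(x)-c'$. The left-hand side then has zero integral over $\Omega$, because $y-z$ is constant. On the other hand, by~\eqref{eq:density} and since $d\geq2$, for almost every $x$ the point $G_\xi(x)$ is off the line through $c$ and $c'$. The integral is thus positive, a contradiction.

Finally, if $|c|>L$ then $\Phi(G_\xi(x)-c)\cdot c<0$ for all $x\in\Omega$. Hence $|c(\xi)|\leq L$. The graph of $c$ is closed by the continuity of $G$, so $c$ is continuous.
\end{proof}

\section{High-dimensional setting}\label{sec:high}

\subsection{Upper bound in terms of the volume: Proof of Theorem~\ref{thm:volume}}

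The case $m=0$ is Weinberger's (it is the argument below with no folding), so let $m\geq1$. Let $B\subset\R^d$ be the ball of radius $R$ about the origin with $|B|=2^{-m}|\Omega|$, and put
\[
\kappa:=\mu_2(B)=2^{2m/d}\mu_*(\Omega).
\]
We recall the trial functions of~\cite{Weinberger} (see also~\cite[Sec.~7.1]{Henrot}). The eigenvalue $\kappa$ has the eigenfunctions $g(|x|)x_a/|x|$, $a=1,\dots,d$. Here $g$ is smooth on $[0,R]$, satisfies $g'>0$ on $[0,R)$, and solves
\[
g''+\frac{d-1}{r}\,g'+\Big(\kappa-\frac{d-1}{r^2}\Big)g=0,\qquad g(0)=g'(R)=0.
\]
Extend $g$ by the constant $g(R)$ for $r>R$, and define
\[
b(r):=g'(r)^2+(d-1)\frac{g(r)^2}{r^2},\qquad h(r):=b(r)-\kappa g(r)^2 .
\]
On $(0,R)$ the differential equation gives
\[
b'=-2\kappa gg'-\frac{2(d-1)}{r^3}\,(rg'-g)^2\leq0.
\]
The function $b$ is continuous at $R$ and decreasing beyond it. Hence $h$ is non-increasing on $(0,\infty)$. Summing the Rayleigh identities of the $d$ eigenfunctions, we also have
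\begin{equation}\label{eq:hzero}
\int_Bh(|y|)\,dy=0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Suppose that $\mu_{m+2}(\Omega)>\kappa$. By~\eqref{eq:minmax}, the spectral subspace of the Neumann Laplacian corresponding to $[0,\kappa]$ has dimension at most $m+1$. It contains the constants, so it is spanned by $1$ and some functions $f_1,\dots,f_m\in L^2(\Omega)$, some of which may be zero. By the spectral theorem,
\begin{equation}\label{eq:gap}
\int_\Omega|\nabla u|^2>\kappa\int_\Omega u^2
\qquad\text{for all non-zero $u\in H^1(\Omega)$ orthogonal to $1,f_1,\dots,f_m$.}
\end{equation}

Choose $L$ with $\Omega\subset\overline{B}_L$. Let $G_\xi$, $\Phi$ and $c(\xi)$ be as in Lemmas~\ref{lem:fold} and~\ref{lem:centre}, for the function $g$ above. The formulae
\[
s_i(\xi):=\int_\Omega f_i(x)\,\Phi\big(G_\xi(x)-c(\xi)\big)\,dx,\qquad i=1,\dots,m,
\]
define continuous sections of $E$. By Lemma~\ref{lem:zero} they have a common zero $\xi$, which we now fix.

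Let $u_1,\dots,u_d$ be the components of $\Phi(G_\xi(x)-c(\xi))$ in an orthonormal basis of $E(\xi)$. These functions are Lipschitz, so they belong to $H^1(\Omega)$. They are orthogonal to $1$ by~\eqref{eq:centre} and to $f_1,\dots,f_m$ by the choice of $\xi$. Near almost every point $G_\xi$ is an isometry. Writing $r(x):=|G_\xi(x)-c(\xi)|$, we therefore have almost everywhere
\[
\sum_{a=1}^du_a^2=g(r)^2>0,\qquad\sum_{a=1}^d|\nabla u_a|^2=b(r).
\]
Summing~\eqref{eq:gap} over the non-zero components gives
\begin{equation}\label{eq:positive}
0<\int_\Omega h(r(x))\,dx=\int_{\R^d}h(|y|)\,\varrho(y)\,dy.
\end{equation}
Here we have identified $E(\xi)$ isometrically with $\R^d$, sending $c(\xi)$ to the origin, and $\varrho$ is the density in~\eqref{eq:density}.

The function $\varrho-2^m\mathbf{1}_B$ has zero integral. It is non-positive in $B$ and non-negative outside $B$. Since $h$ is non-increasing, it follows from~\eqref{eq:hzero} that
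\[
\int_{\R^d}h(|y|)\,\varrho(y)\,dy
=\int_{\R^d}\big(h(|y|)-h(R)\big)\big(\varrho(y)-2^m\mathbf{1}_B(y)\big)\,dy\leq0.
\]
This contradicts~\eqref{eq:positive}.
\end{proof}

\subsection{The first two eigenvalues: Proof of Theorem~\ref{thm:high}}

We start by making the constants explicit. The function $x_1(1-|x|^2/3)$ has zero mean in $B_1$. With $p(r):=r-r^3/3$, its Rayleigh quotient is the ratio of
\[
\int_0^1\Big(p'^2+(d-1)\frac{p^2}{r^2}\Big)r^{d-1}\,dr=\frac{4(d+5)}{9(d+4)}
\qquad\text{and}\qquad
\int_0^1p^2r^{d-1}\,dr=\frac{4(d^2+12d+38)}{9(d+2)(d+4)(d+6)}.
\]
Therefore
\[
\mu_2(B_1)\leq q_d:=\frac{(d+2)(d+5)(d+6)}{d^2+12d+38}<d+2.
\]
Theorem~\ref{thm:volume} with $m=d-1$ and $m=d$ now gives
\begin{equation}\label{eq:beta}
\mu_{d+1}(\Omega)\leq\beta_d\,\lambda_*(\Omega),
\qquad
\mu_{d+2}(\Omega)\leq2^{2/d}\beta_d\,\lambda_*(\Omega),
\qquad\text{where}\quad
\beta_d:=\frac{4^{1-1/d}\,q_d}{j_1^2}.
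\end{equation}
We shall also use Rayleigh's sum formula~\cite[\S15.51]{Watson}, which in our notation reads
\begin{equation}\label{eq:rayleigh}
\sum_{n\geq1}j_n^{-4}=\frac{1}{2d^2(d+2)}.
\end{equation}
In particular, $j_1^2>d\sqrt{2(d+2)}$.

\begin{proof}[Proof of Theorem~\ref{thm:high}]
The Faber--Krahn and Krahn--Szeg\H{o} inequalities state that $\lambda_1(\Omega)\geq\lambda_*(\Omega)$ and $\lambda_2(\Omega)\geq2^{2/d}\lambda_*(\Omega)$; see~\cite[Thms.~3.2.1 and~4.1.1]{Henrot}. By~\eqref{eq:beta}, it remains to check that $\beta_d\leq0.995$ for $d\geq5$.
\begin{itemize}
\item If $d=5$, then $j_1$ is the first positive root of $\tan x=x$, so $j_1>4.49$. Also $q_5=770/123<6.27$ and $4^{4/5}<3.04$. Hence $\beta_5<0.95$.
\item If $d=6$, then $j_1^2>24$, $q_6=528/73<7.24$ and $4^{5/6}<3.18$. Hence $\beta_6<0.96$.
\item If $d\geq7$, then $\beta_d<\eta(d)$, where $\eta(x):=4^{1-1/x}\sqrt{x+2}\,/(\sqrt2\,x)$. For $x\geq3$ we have
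\[
\frac{\eta'(x)}{\eta(x)}<\frac{\log4}{x^2}-\frac1{2x}<0.
\]
Since $4^{6/7}<3.282$, we get $\beta_d<\eta(7)<3\cdot3.282/(7\sqrt2)<0.995$.\qedhere
\end{itemize}
\end{proof}

\section{Low-dimensional setting}\label{sec:low}

Two lemmas are needed for Theorem~\ref{thm:gain}. The first one converts a large value of $\mu_{d+1}$ into a lower bound for one directional derivative.

\begin{lemma}\label{lem:direction}
For every non-empty bounded open set $\Omega\subset\R^d$ there is a unit vector $e$ such that
\begin{equation}\label{eq:direction}
\int_\Omega|\partial_eu|^2\geq\mu_{d+1}(\Omega)\,\frac1{|\Omega|}\Big(\int_\Omega u\Big)^2
\qquad\text{for all }u\in H^1_0(\Omega).
\end{equation}
\end{lemma}

\begin{proof}
Place the origin at the barycentre of $\Omega$, and let $e$ minimise $\int_\Omega(e\cdot x)^2\,dx$ among unit vectors. The affine functions form a subspace of $H^1(\Omega)$ of dimension $d+1$. Using it in~\eqref{eq:minmax}, we get
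\[
\mu_{d+1}(\Omega)\int_\Omega(e\cdot x)^2\,dx\leq|\Omega|.
\]
Multiplying $\partial_eu$ by $e\cdot x$ and integrating by parts gives $\int_\Omega u=-\int_\Omega(e\cdot x)\,\partial_eu$. The Cauchy--Schwarz inequality now yields~\eqref{eq:direction}.
\end{proof}

The second lemma is a Faber--Krahn inequality containing the same non-local term.

\begin{lemma}\label{lem:nonlocal}
Let $\gamma>0$ and $\Lambda\in(1,j_2^2/j_1^2)$ satisfy~\eqref{eq:cond2}. Then, for every non-empty bounded open set $U\subset\R^d$ and every non-negative $w\in H^1_0(U)$,
\begin{equation}\label{eq:nonlocal}
\int_U|\nabla w|^2\geq\lambda_*(U)\left[\Lambda\int_Uw^2-\frac{\gamma}{|U|}\Big(\int_Uw\Big)^2\right].
\end{equation}
\end{lemma}

\begin{proof}
Schwarz symmetrisation preserves the right-hand side and does not increase the left-hand side. After rescaling, we may thus assume that $U=B_1$ and that $w$ is radial.

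Write $w=\sum_{n\geq1}a_n\varphi_n$, where $\varphi_n$ are the $L^2$-normalised radial Dirichlet eigenfunctions of $B_1$, with eigenvalues $j_n^2$. The divergence theorem and Rellich's identity give
\[
j_n^2\int_{B_1}\varphi_n=-d|B_1|\,\varphi_n'(1),
\qquad
d|B_1|\,\varphi_n'(1)^2=2j_n^2 .
\]
With a suitable choice of signs, therefore, $\int_{B_1}\varphi_n=\sqrt{2d|B_1|}\,/j_n$. Put
\[
\omega_n:=\frac{j_n^2}{j_1^2},\qquad
\delta:=\frac{2d\gamma}{j_1^2},\qquad
s:=\sum_{n\geq1}\frac{a_n}{\sqrt{\omega_n}}.
\]
After division by $j_1^2$, inequality~\eqref{eq:nonlocal} becomes
\begin{equation}\label{eq:series}
(\Lambda-1)\,a_1^2\leq\delta s^2+\sum_{n\geq2}(\omega_n-\Lambda)\,a_n^2 .
\end{equation}

Since $a_1=s-\sum_{n\geq2}a_n/\sqrt{\omega_n}$ and $\omega_n>\Lambda$ for $n\geq2$, the Cauchy--Schwarz inequality gives
\[
a_1^2\leq\bigg(\frac1\delta+\sum_{n\geq2}\frac1{\omega_n(\omega_n-\Lambda)}\bigg)
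\bigg(\delta s^2+\sum_{n\geq2}(\omega_n-\Lambda)\,a_n^2\bigg).
\]
Moreover, by~\eqref{eq:rayleigh},
\[
\sum_{n\geq2}\frac1{\omega_n(\omega_n-\Lambda)}
\leq\frac{\omega_2}{\omega_2-\Lambda}\sum_{n\geq2}\frac1{\omega_n^2}
=\frac{j_2^2}{j_2^2-\Lambda j_1^2}\left(\frac{j_1^4}{2d^2(d+2)}-1\right).
\]
Thus~\eqref{eq:series} follows from~\eqref{eq:cond2}.
\end{proof}

\subsection{Gain over the Faber--Krahn inequality: Proof of Theorem~\ref{thm:gain}}

\begin{proof}[Proof of Theorem~\ref{thm:gain}]
We abbreviate $\mu:=\mu_{d+1}(\Omega)$ and $\lambda_*:=\lambda_*(\Omega)$. Choose coordinates $x=(x',x_d)$ in which the vector of Lemma~\ref{lem:direction} points along the last axis. Let $\phi\geq0$ be a first Dirichlet eigenfunction with $\int_\Omega\phi^2=1$, and set
\[
A:=\frac1{|\Omega|}\Big(\int_\Omega\phi\Big)^2,
\qquad
D:=\int_\Omega\big(|\nabla_{x'}\phi|^2+\alpha^d|\partial_d\phi|^2\big).
\]
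By Lemma~\ref{lem:direction},
\begin{equation}\label{eq:split}
\lambda_1(\Omega)=D+(1-\alpha^d)\int_\Omega|\partial_d\phi|^2\geq D+(1-\alpha^d)\,\mu A .
\end{equation}

To estimate $D$, consider the function $w(y):=\phi(y',\alpha^{d/2}y_d)$ on the stretched set
\[
U:=\{y\in\R^d:(y',\alpha^{d/2}y_d)\in\Omega\}.
\]
We have $|U|=\alpha^{-d/2}|\Omega|$, whence $\lambda_*(U)=\alpha\lambda_*$. A change of variables gives
\[
\int_U|\nabla w|^2=\alpha^{-d/2}D,\qquad
\int_Uw^2=\alpha^{-d/2},\qquad
\frac1{|U|}\Big(\int_Uw\Big)^2=\alpha^{-d/2}A .
\]
Lemma~\ref{lem:nonlocal} therefore yields $D\geq\alpha\lambda_*(\Lambda-\gamma A)$.

By hypothesis $0\leq\mu/(\beta\lambda_*)\leq1$. As $D\geq0$, we deduce that
\[
D\geq\frac{\mu}{\beta\lambda_*}\,D\geq\frac{\mu}{\beta}\,\alpha\,(\Lambda-\gamma A).
\]
Inserting this in~\eqref{eq:split} and using~\eqref{eq:cond1}, we conclude that
\[
\lambda_1(\Omega)\geq\frac{\mu}{\beta}\Big[\alpha\Lambda+\big(\beta(1-\alpha^d)-\alpha\gamma\big)A\Big]
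\geq\frac{\alpha\Lambda}{\beta}\,\mu .\qedhere
\]
\end{proof}

\subsection{The Levine--Weinberger inequality: Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $d\geq5$ the claim is contained in Theorem~\ref{thm:high}. For $d=3,4$ we apply Theorem~\ref{thm:gain} with a number $\beta\geq\beta_d$, so that its hypothesis on $\Omega$ holds by~\eqref{eq:beta}.

\medskip\noindent
\textbf{Dimension $d=3$.}
Here $j_n=n\pi$ and $q_3=360/83$. Since $4^{2/3}<2.52$ and $9.8696<\pi^2<9.8697$, we have
\[
\beta_3<\frac{2.52\cdot360}{83\cdot9.8696}<1.1075 .
\]
We take
\[
\alpha=0.77,\qquad\beta=1.1075,\qquad\gamma=0.78,\qquad\Lambda=1.445 .
\]
Condition~\eqref{eq:cond1} holds because
\[
\alpha\gamma=0.6006<0.6018<1.1075\cdot0.543467=\beta(1-\alpha^3).
\]
As $\pi^4/90<1.0824$, the left-hand side of~\eqref{eq:cond2} is
\[
0.445\left[\frac{\pi^2}{4.68}+\frac4{2.555}\Big(\frac{\pi^4}{90}-1\Big)\right]
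<0.445\,(2.109+0.130)<1 .
\]
Therefore
\[
\mu_4(\Omega)\leq\frac{1.1075}{1.11265}\,\lambda_1(\Omega)\leq0.996\,\lambda_1(\Omega).
\]

\medskip\noindent
\textbf{Dimension $d=4$.}
The first two positive zeros of $J_1$ are $3.8317\ldots$ and $7.0155\ldots$ (see the tables in~\cite{Watson}). We only use $3.83<j_1<3.84$ and $j_2>7$. Since $q_4=90/17$ and $4^{3/4}<2.83$, we have $\beta_4<1.03$. We take
\[
\alpha=0.8,\qquad\beta=1.03,\qquad\gamma=0.75,\qquad\Lambda=1.35 .
\]
Condition~\eqref{eq:cond1} reads $0.6\leq1.03\cdot0.5904$, which is true. As $j_2^2/j_1^2>3>2\Lambda$, the left-hand side of~\eqref{eq:cond2} is less than
\[
0.35\left[\frac{3.84^2}{6}+2\Big(\frac{3.84^4}{192}-1\Big)\right]<0.35\,(2.458+0.266)<1 .
\]
Therefore $\mu_5(\Omega)\leq(1.03/1.08)\,\lambda_1(\Omega)\leq0.996\,\lambda_1(\Omega)$.
\end{proof}

\end{document}
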